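\documentclass[11pt,reqno,oneside]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\ee{\mathrm e}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Finite speed and Sobolev bounds for the KS equation]{Finite speed of propagation and optimal Sobolev bounds for the Kuramoto-Sivashinsky equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $u_t+uu_x+u_{xx}+u_{xxxx}=0$ on the line and on long periodic intervals.
On the line, we show that a compactly supported disturbance of any size spreads no faster than a universal speed.
For $L$-periodic solutions, we obtain $\limsup_{t\to\infty}\|u(t)\|_{\dot H^s}\leq C_sL^{1/2}$ for every $s>0$.
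This estimate involves neither a time average nor a logarithm, and the power of $L$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
This paper concerns real-valued solutions of the Kuramoto-Sivashinsky (KS) equation
\begin{equation}
 u_t+uu_x+u_{xx}+u_{xxxx}=0,\qquad t\geq0,\quad x\in\RR.
 \label{KS}
\end{equation}
We prove that a solution with compactly supported initial datum is exponentially small outside a cone $|x|\leq Vt+b$, where $V$ does not depend on the datum.
We also prove that every $L$-periodic solution satisfies $\|u(t)\|_{\dot H^s}\leq C_sL^{1/2}$ at all sufficiently large times, for each $s>0$.

Equation~\eqref{KS} describes the slope of an unstable flame front~\cite{S} and the phase gradient of a chemical oscillation~\cite{KT}.
Its solutions are believed to be extensive, in the sense that their local behavior is insensitive to the size of the domain.
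For mean-zero solutions of period $L$, this leads to the conjecture $\limsup_{t\to\infty}\|u(t)\|_{L^2}\leq CL^{1/2}$.
After a series of bounds with larger powers of $L$ in~\cite{NST,I,G,CEES,GO,BG}, Otto~\cite{O} reached the power $5/6$ for the $L^2$ norm, and the power $1/2$ for the $\dot H^s$ norms with $1/3<s\leq2$.
His estimates, which were refined in~\cite{GJO}, are averaged in time and lose logarithms.
Ingimarson, Kukavica, and Xu~\cite{IKX} recently removed both the average and the logarithm from the $L^2$ bound, keeping the power $5/6$.

On the line, extensivity predicts that a localized disturbance creates a chaotic region which grows linearly in time.
Simulations show fronts moving at the speed $1.62\ldots$ given by the linearized equation; see~\cite{vS}, and see~\cite{AHS} for a survey of invasion problems.
For the Swift-Hohenberg and Ginzburg-Landau equations, the speed was bounded in~\cite{CE,ESS} by exponentially weighted energy estimates, in which the nonlinearity has a good sign.
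For~\eqref{KS}, the same computation produces the flux $\int\ee^{x}u^3\,dx$, which has no sign.
Moreover, the energy identity gives only $\|u(t)\|_{L^2}\leq\ee^{t/4}\|u(0)\|_{L^2}$, and van Baalen and Eckmann~\cite{BE} showed that there is no absorbing ball in $L^\infty(\RR)$.
We are not aware of an earlier proof that the speed is finite.

Our starting point is the idea in~\cite{IKX} of modifying the energy so that the nonlinearity becomes dissipative.
The modification used here is different.
We write $u=h_x$ and weight the energy by $z^{-7/3}$, where $z$ is the height of $h$ above a barrier.
Functionals of the form $\int z^{-p}z_x^2\,dx$ were used for the thin film equation by Laugesen~\cite{La}.
The fact that an energy inequality for $u$ forces a comparison principle for $h$ is due, for the inviscid Burgers equation, to De~Lellis, Otto, and Westdickenberg~\cite{DOW}.
Lamy and Otto~\cite{LO} made it quantitative, and Giacomelli and Otto~\cite{GO} used the Burgers limit to bound solutions of~\eqref{KS}.
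Our results have two limitations: they do not identify the speed, and they do not settle the conjecture above, which is the endpoint $s=0$.

The theorems are stated in Section~\ref{sec2}.
In Section~\ref{sec3}, we motivate and state the weighted energy inequality, Proposition~\ref{P1}.
We deduce from it a comparison principle and then the finite speed of propagation.
In Section~\ref{sec4}, we compare $h$ with the Hopf-Lax formula and obtain a bound for arbitrary bounded data.
Section~\ref{sec5} gives the Sobolev bounds.
There we show that $u$ is controlled near the points where a parabola touches $h$ from below, and that long gaps between such points are exponentially rare.
Proposition~\ref{P1} is proven in Section~\ref{sec6}.

\section{Main results}\label{sec2}
We call a function \emph{regular} if it is smooth and bounded together with all its derivatives, uniformly on compact time intervals.
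The letters $C$ and $c$ stand for positive universal constants, and $\jb{x}=(1+x^2)^{1/2}$.
Integrals without limits are taken in $x$ over $\RR$.

A regular datum $u_0$ generates a unique regular solution, which continues as long as $\|u(t)\|_{L^\infty}$ stays bounded.
This follows in the usual way from the Duhamel formula and the estimate $\|\partial_x^j\ee^{-t\partial_x^4}f\|_{L^\infty}\leq C_jt^{-j/4}\|f\|_{L^\infty}$.
By Theorem~\ref{T2} below, all these solutions are global.

\begin{Theorem}\label{T1}
Let $u$ and $\bar u$ be regular solutions of~\eqref{KS} such that $u(0)-\bar u(0)$ has compact support and $|\bar u|+|\bar u_x|\leq N$ on $[0,\infty)\times\RR$.
Then, with $V=C(1+N)$, there is $b>0$, depending on the data, such that
\begin{equation}
 \int_{|x|\geq Vt+b}\ee^{|x|-Vt-b}\,|u-\bar u|^2\,dx\leq1,\qquad t\geq0.
 \label{cone}
\end{equation}
If $\bar u=0$, then $V$ is universal and
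\begin{equation}
 \limsup_{T\to\infty}\frac1{T^2}\int_0^T\|u(t)\|_{L^2(\RR)}^2\,dt\leq C.
 \label{lin}
\end{equation}
\end{Theorem}

The background $\bar u$ may be any spatially periodic solution, including a chaotic one.
The second theorem applies to data with neither decay nor periodicity.

\begin{Theorem}\label{T2}
For every regular $u_0$, the solution of~\eqref{KS} is global and satisfies
\begin{equation}
 \|u(t)\|_{L^\infty}\leq C\|u_0\|_{L^\infty}+C\log(2+t),\qquad t\geq0.
 \label{sup}
\end{equation}
\end{Theorem}

The third theorem gives the conjectured power of $L$, at every large time, for all derivatives of positive order.

\begin{Theorem}\label{T3}
For every $s>0$, there is $C_s$, depending only on $s$, such that every smooth mean-zero solution of~\eqref{KS} with period $L\geq1$ satisfies
\begin{equation}
 \limsup_{t\to\infty}\bigl\||\partial_x|^su(t)\bigr\|_{L^2(0,L)}\leq C_sL^{1/2}.
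 \label{sob}
\end{equation}
\end{Theorem}

The three theorems are proven in Sections~\ref{sec3}, \ref{sec4}, and~\ref{sec5}, respectively.
The proof of Theorem~\ref{T2} does not use Theorem~\ref{T1}.

\section{Proof of Theorem~\ref{T1}}\label{sec3}
We work with a potential $h$, for which $h_x=u$ is regular and
\begin{equation}
 h_t+\tfrac12h_x^2+\delta h_{xx}+h_{xxxx}=0,\qquad 0\leq\delta\leq1.
 \label{H}
\end{equation}
Every regular solution of~\eqref{KS} has such a potential, with $\delta=1$.
We allow other values of $\delta$ because of the scaling
\begin{equation}
 h\mapsto r^2h(r^4t,rx),\qquad u\mapsto r^3u(r^4t,rx),\qquad \delta\mapsto r^2\delta.
 \label{scal}
\end{equation}
All constants are independent of $\delta\in[0,1]$.

\subsection{A model computation}
Let $z>0$ be a smooth solution of $z_t+\frac12z_x^2=0$, and set $w=z_x$.
Then $(w^2)_t=-\frac23(w^3)_x$, and an integration by parts gives
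\[
 \frac{d}{dt}\int z^{-p}w^2=\Bigl(\frac p2-\frac{2p}3\Bigr)\int z^{-p-1}w^4=-\frac p6\int z^{-p-1}w^4.
\]
Thus the nonlinearity damps the weighted energy.
The quartic term controls the square of this energy if $z^{1-p}$ is integrable, which for linearly growing $z$ means $p>2$.
On the other hand, the fourth derivative in~\eqref{H} does not commute with the weight, and it produces the error $\int z^{-p-4}w^6$.
Under~\eqref{scal}, the weighted energy is multiplied by $r^{5-2p}$.
It is therefore subcritical, and can absorb this error, when $p<5/2$.
We take $p=7/3$.

\subsection{The weighted energy inequality}
We measure $h$ against a \emph{reference solution} $\bar h$ of~\eqref{H}, whose slope $\bar u=\bar h_x$ satisfies $|\bar u_x|\leq1$.
Either $\bar u$ is regular, or
\begin{equation}
 \bar h=q-\delta\log(T-t),\qquad q(t,x)=\text{const}-\frac{(x-\xi)^2}{2(T-t)},\qquad t\leq T-1.
 \label{par}
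\end{equation}
Put $g=h-\bar h$, $w=g_x$, and $D_t=\partial_t+\bar u\partial_x$.
Then
\begin{equation}
 D_tg=-\tfrac12w^2-\delta w_x-w_{xxx},\qquad
 D_tw=-\bar u_xw-ww_x-\delta w_{xx}-w_{xxxx}.
 \label{gw}
\end{equation}
Let $A\geq0$, $a\in[0,2]$, and $\lambda\in[\delta,2]$ be constants.
Let $\Theta$ and $\omega>0$ be smooth functions of $(t,x)$ with
\[
 |\Theta_x|\leq a,\qquad|\Theta_{xx}|\leq a,\qquad \omega_x^2\leq\lambda\omega^2,\qquad|\omega_{xx}|\leq\lambda\omega.
\]
We define
\[
 z=g+\Theta,\qquad \rho=\omega z^{-7/3},\qquad E=w^2+A,\qquad J=\int\rho E.
\]
Near each end of the line, and locally uniformly in time, we require one of the following:
\begin{enumerate}
\item[(a)] $\omega=1$, $\bar u$ is regular, $\Theta_t$ is bounded, and $z$ grows at least linearly;
\item[(b)] $\omega=1$, $\bar h$ is given by~\eqref{par}, and $\Theta_t$ is bounded;
\item[(c)] $A=0$, $\bar u$ is regular, $\Theta_t$ is bounded, $\omega$ and $\omega_t$ are $O(\ee^{|x|})$, and $w$ and its derivatives are $O(\ee^{-|x|})$.
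\end{enumerate}
These conditions serve only to justify integrations by parts, and they hold in every application below.

\begin{Proposition}\label{P1}
There is a universal $H_*\geq1$ with the following property.
At every time at which
\begin{equation}
 z\geq H_*,\qquad A\leq z^{5/2},\qquad\int z^{-7/3}w^2\leq1,
 \label{hyp}
\end{equation}
we have
\begin{equation}
 \frac{dJ}{dt}+\frac14\int\frac{\rho E^2}{z}\leq\int\rho E\,\Gamma,
 \label{main}
\end{equation}
where
\[
 \Gamma=|\bar u_x|+C\lambda^2+\frac{Ca^2}{z}+\frac73\,\frac{A-D_t\Theta}{z}+\frac{D_t\omega}{\omega}+Cz\frac{\omega_x^2}{\omega^2}.
\]
\end{Proposition}

The proof is given in Section~\ref{sec6}.
Suppose that $\omega=1$, $\Gamma\leq\beta$, and $\int z^{-4/3}\leq B$, where $\beta$ and $B$ are positive constants.
Then~\eqref{main} and the Cauchy-Schwarz inequality give
\begin{equation}
 \frac{dJ}{dt}\leq\beta J-\frac{J^2}{4B}.
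 \label{ode}
\end{equation}
If~\eqref{ode} holds on $[t_0,t]$, then
\begin{equation}
 J(t)\leq\max\{J(t_0),4B\beta\}\qquad\text{and}\qquad J(t)\leq4B\Bigl(\beta+\frac1{t-t_0}\Bigr).
 \label{ode2}
\end{equation}

\subsection{A comparison principle}
The next statement says that $h$ cannot reach a barrier which descends, relative to $\bar h$, at a large universal rate.

\begin{Proposition}\label{P2}
There is a universal $H\geq H_*$ such that the following holds with $K=H^{5/2}$.
Let $\Theta$ be smooth, with $\Theta_t$ bounded and $|\Theta_x|,|\Theta_{xx}|\leq1$, and set $G=g+\Theta$.
Assume that, on $[t_0,t_1]\times\RR$,
\begin{equation}
 D_t\Theta\geq0\quad\text{everywhere},\qquad D_t\Theta\geq K\quad\text{wherever }G<K.
 \label{bar}
\end{equation}
Assume also that, at time $t_0$,
\begin{equation}
 G\geq K,\qquad\sup_{x_0\in\RR}\int\bigl(G+|x-x_0|\bigr)^{-7/3}w^2\leq\frac12H^{-1/3}.
 \label{init}
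\end{equation}
Then $G>H$ on $[t_0,t_1]\times\RR$.
\end{Proposition}

\begin{proof}
The constants $C$ in this proof do not depend on $H$.
The function $t\mapsto\inf_xG$ is continuous, since either $G_t$ is bounded or $G$ grows quadratically.
Suppose that it first reaches $H$ at a time $t_2\leq t_1$, and choose $x_2$ with $G(t_2,x_2)\leq H+1$.
Let $\dot X=\bar u(t,X)$ with $X(t_2)=x_2$, and write $y=x-X(t)$.

On $[t_0,t_2]$, we apply Proposition~\ref{P1} with $\Theta+\jb{y}$ in place of $\Theta$, and with $\omega=1$, $A=K$, $a=2$, and $\lambda=1$.
Then $z=G+\jb y\geq H+|y|$, so that $A\leq z^{5/2}$ and $\int z^{-4/3}\leq6H^{-1/3}$.
Since $|\bar u_x|\leq1$, we have $D_t\jb y\geq-|y|$.
Together with~\eqref{bar}, this gives $A-D_t(\Theta+\jb y)\leq z$, and hence $\Gamma\leq C$.
By~\eqref{init},
\[
 J(t_0)\leq\tfrac12H^{-1/3}+K\int(K+|y|)^{-7/3}\leq H^{-1/3}
\]
for large $H$.
The inequality~\eqref{ode} holds as long as $J\leq1$.
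By~\eqref{ode2} and continuity, $J\leq CH^{-1/3}<1$ on all of $[t_0,t_2]$.

On the other hand, $|z_x|\leq|w|+2\leq3E^{1/2}$, and therefore $E\geq\frac13K^{1/2}|z_x|$.
At time $t_2$, the function $z$ is at most $H+2$ at $x_2$ and tends to infinity with $x$.
Consequently,
\[
 J(t_2)\geq\tfrac13K^{1/2}\int z^{-7/3}|z_x|\geq\tfrac14H^{5/4}(H+2)^{-4/3}\geq cH^{-1/12}.
\]
For large $H$, this contradicts the upper bound.
\end{proof}

From now on, $H$ and $K$ are fixed.

\subsection{End of the proof}
We use a barrier in the shape of a moving ramp.
It keeps $h$ from falling too far behind the front, and this in turn keeps the solution small ahead of the front.

\begin{proof}[Proof of Theorem~\ref{T1}]
By the symmetry $u(t,x)\mapsto-u(t,-x)$, it suffices to treat $x\to+\infty$.
Apply~\eqref{scal} with $r^3=(1+N)^{-1}$, so that $|\bar u|,|\bar u_x|\leq1$.
We shall prove
\begin{equation}
 \int_{y\geq0}\ee^yw^2\,dx\leq\frac14,\qquad y=x-Vt-b,
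 \label{goal}
\end{equation}
for a universal $V$.
Undoing the scaling multiplies the speed by $1+N$ and steepens the weight, so~\eqref{cone} follows after $b$ is enlarged.

Normalize the potentials so that $g(0,x)=0$ for large $x$.
The function $g$ solves the linear equation $g_t+\frac12(u+\bar u)g_x+\delta g_{xx}+g_{xxxx}=0$, whose coefficients are regular.
The Duhamel formula with the weight $\ee^x$ shows that $\ee^xg$ is regular.

Fix smooth functions $\Psi$ and $\phi$ with $0\leq\Psi'',\phi''\leq1$ and
\[
 \Psi'=-1\ \text{on }(-\infty,2],\qquad\Psi=K+1\ \text{on }[4,\infty),\qquad
 \phi=0\ \text{on }(-\infty,0],\qquad\phi'=1\ \text{on }[2,\infty).
\]
Both are evaluated at $y$.
We choose first $V\geq K+2$ and then $b$ sufficiently large.
In particular, $g(0,\cdot)=0$ on $\{y\geq0\}$.
Suppose that
\begin{equation}
 |g|\leq1\quad\text{for }y\geq0\text{ and }0\leq t\leq t_1.
 \label{boot}
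\end{equation}

\textit{Step~1. The lower bound behind the front.}
We apply Proposition~\ref{P2} with $\Theta=\Psi$.
We have $D_t\Psi=(V-\bar u)|\Psi'|\geq0$.
This is at least $K$ for $y\leq2$, while $g+\Psi\geq K$ for $y\geq2$ by~\eqref{boot}.
Thus~\eqref{bar} holds.
Since $g(0)$ is bounded and $w(0)$ has compact support, \eqref{init} holds for large $b$.
We conclude that $g+\Psi>0$ on $[0,t_1]\times\RR$.

\textit{Step~2. The energy ahead of the front.}
We apply Proposition~\ref{P1} with $\Theta=2\Psi$, $\omega=\ee^\phi$, $A=0$, and $a=\lambda=2$.
By Step~1, $z\geq\Psi$.
Hence $z\geq H_*$ everywhere, and $z\geq|y|$ for $y\leq0$.
By~\eqref{boot}, $z\leq C$ for $y\geq0$.
Also,
\[
 \Gamma\leq C-\frac{V|\Psi'|}{z}-\Bigl(\frac V2-Cz\Bigr)\phi'.
\]
For large $V$, it follows that $\Gamma\leq-1$ outside the set $F=\{y\leq0,\ z\geq cV\}$.
On $F$ we have $\omega=1$ and $\Gamma\leq C$, so that $(\Gamma+1)w^2-w^4/(4z)\leq Cz$.
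As long as $J\leq1$, we therefore get
\[
 \frac{dJ}{dt}+J\leq C\int_Fz^{-4/3}\leq C\int\max\{cV,|y|\}^{-4/3}\leq CV^{-1/3}.
\]
For large $b$, we have $J(0)\leq V^{-1/3}$, and thus $J\leq CV^{-1/3}<1$ on $[0,t_1]$.
Since $\rho\geq c\ee^y$ for $y\geq0$, this gives~\eqref{goal} on $[0,t_1]$, once $V$ is a large universal constant.

By~\eqref{goal} and the Cauchy-Schwarz inequality, $|g|\leq\frac12\ee^{-y/2}$ for $y\geq0$.
This improves~\eqref{boot}.
By continuity, \eqref{boot} and~\eqref{goal} hold for all times.

\textit{Step~3. The total energy.}
Let $\bar h=0$.
Proposition~\ref{P2} with $\Theta=G_0+Kt$, where $G_0$ is large depending on the datum, gives $h\geq-G_0-Kt$.
By~\eqref{cone}, the integral of $|h(T)-h(0)|$ over $|x|\geq VT+b$ is bounded uniformly in $T$.
Integrating~\eqref{H}, we obtain
\[
 \frac12\int_0^T\|u\|_{L^2}^2\,dt=\int\bigl(h(0)-h(T)\bigr)\leq2VKT^2+O(T),
\]
which proves~\eqref{lin}.
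\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{sec4}
Denote the Hopf-Lax semigroup by
\[
 S_\tau f(x)=\inf_y\Bigl(f(y)+\frac{(x-y)^2}{2\tau}\Bigr).
\]
It does not increase the Lipschitz constant, and $S_\tau f-x^2/(2\tau)$ is concave.

\subsection{Comparison with the Hopf-Lax formula}
We call $P(x)=\text{const}-\kappa(x-\xi)^2/2$ an \emph{admissible parabola} if $0<\kappa\leq1$.
If such a parabola lies below $h$ at some time, and $|u|\leq M$ at that time, then
\[
 |u-P'|\leq5M+2(h-P)^{1/2}.
\]
Indeed, let $d=|x-\xi|$.
The bound is clear if $\kappa d\leq4M$, and otherwise $h-P\geq\kappa d^2/2-Md\geq(\kappa d)^2/4$.
For all $Z>0$ and $x_0\in\RR$, it follows that
\begin{equation}
 \int\bigl(h-P+Z+|x-x_0|\bigr)^{-7/3}(u-P')^2\leq C\bigl(M^2Z^{-4/3}+Z^{-1/3}\bigr).
 \label{crude}
\end{equation}

\begin{Lemma}\label{L1}
Let $q$ be as in~\eqref{par}.
If $h\geq q$ and $|u|\leq M$ at time $t'$, then
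\[
 h(t)\geq q(t)-C(1+M)^{3/2}-K(t-t'),\qquad t'\leq t\leq T-1.
\]
\end{Lemma}

\begin{proof}
Apply Proposition~\ref{P2} with $\bar h=q+\delta\log\frac{T-t'}{T-t}\geq q$ and $\Theta=Z+K(t-t')$.
By~\eqref{crude}, the condition~\eqref{init} holds for $Z=C(1+M)^{3/2}$.
\end{proof}

The opposite bound is elementary.
Let $\eta$ be the multiple of $(1-x^2)_+^8$ with integral one, and set $\eta_r=r^{-1}\eta(\cdot/r)$, where $\delta r^2\leq1$.
With $v=\eta_r*u$, equation~\eqref{H} gives
\begin{align*}
 \partial_t(\eta_r*h)+\frac12v^2
 &=-\int\Bigl(\frac12\eta_r(x-y)\bigl(u(y)-v(x)\bigr)^2+(\delta\eta_r'+\eta_r''')(x-y)\bigl(u(y)-v(x)\bigr)\Bigr)dy\\
 &\leq\frac12\int_{-r}^r\frac{(\delta\eta_r'+\eta_r''')^2}{\eta_r}\,dy\leq Cr^{-6}.
\end{align*}
Integrating along the segment from $(t',y)$ to $(t,x)$, with $\tau=t-t'>0$, we get
\begin{equation}
 \eta_r*h(t,x)\leq\eta_r*h(t',y)+\frac{(x-y)^2}{2\tau}+Cr^{-6}\tau.
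 \label{sub}
\end{equation}

\begin{Lemma}\label{L2}
Let $\delta\in(0,1]$, and assume that $|u|\leq1$ on $[t',t]\times\RR$.
Then, with $\tau=t-t'$,
\begin{equation}
 \|h(t)-S_\tau h(t')\|_{L^\infty}\leq\mathcal E(\tau):=C\bigl(1+\tau^{5/16}+\delta^3\tau\bigr).
 \label{HL}
\end{equation}
\end{Lemma}

\begin{proof}
Since $|h-\eta_r*h|\leq r$, the upper bound on $h(t)$ follows from~\eqref{sub} with $r=\min\{(1+\tau)^{1/7},\delta^{-1/2}\}$.

For the lower bound, fix $\xi$ and let $T=t+1$.
Choose the constant in $q$ to be $S_{\tau+1}h(t')(\xi)$, so that $h\geq q$ at time $t'$.
Put $t_j=\max\{t',T-2^j\}$.
For each $j\geq0$ with $2^j<\tau+1$, consider the interval $[t_{j+1},t_j]$.
We rescale by~\eqref{scal} with $r^4=\sigma=\min\{2^{j/2},\delta^{-2}\}$.
Since $r^2\delta\leq1$ and $T-t_j\geq\sigma$, Lemma~\ref{L1} applies to the rescaled solution, with $M=r^3$.
In the original variables, it shows that $\min_x(h-q)$ decreases on this interval by at most
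\[
 C\bigl(\sigma^{5/8}+2^j\sigma^{-3/2}\bigr)\leq C\bigl(2^{5j/16}+2^j\delta^3\bigr).
\]
Summing in $j$ gives $h(t,\xi)\geq S_{\tau+1}h(t')(\xi)-\mathcal E(\tau)$.
Finally, $S_{\tau+1}h(t')\geq S_\tau h(t')-\frac12$, because $S_\tau h(t')$ is $1$-Lipschitz.
\end{proof}

\subsection{Difference quotients}
The term $\delta^3\tau$ in~\eqref{HL} acts like a bounded forcing in a Hamilton-Jacobi equation.
Such a forcing allows velocities to grow logarithmically, as shown by Khanin, Khmelev, and Sobolevskii~\cite{KKS}.
The same mechanism produces the logarithm in the next lemma.

\begin{Lemma}\label{L3}
Let $\delta\in(0,1]$, and assume that $|u|\leq1$ on $[0,t]\times\RR$.
Then, for $\ell\geq1$,
\begin{equation}
 D(\ell):=\sup_x\frac{|h(t,x+\ell)-h(t,x)|}{\ell}\leq\|u(0)\|_{L^\infty}+C\ell^{-11/21}+C\delta^{3/2}\log(2+t).
 \label{dq}
\end{equation}
\end{Lemma}

\begin{proof}
Set $\tau=\tau(\ell)=\min\{\ell^{32/21},\ell\delta^{-3/2}\}\geq\ell$.
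Then
\[
 \frac\ell\tau+\frac{4\mathcal E(\tau)}{\ell}\leq\beta(\ell):=C\bigl(\ell^{-11/21}+\delta^{3/2}\bigr).
\]
If $\tau\geq t$, then~\eqref{HL} on $[0,t]$ gives $D(\ell)\leq\|u(0)\|_{L^\infty}+\beta(\ell)$.
If $\tau<t$, then~\eqref{HL} on $[t-\tau,t]$ and the concavity property of $S_\tau$ give
\[
 h(t,x+\ell)+h(t,x-\ell)-2h(t,x)\leq\ell\beta(\ell).
\]
In this case, the mean slope on the right half of any interval of length $2\ell$ is at most $D(2\ell)+\beta(\ell)$, and the mean slope on its left half is at least $-D(2\ell)-\beta(\ell)$.
Every interval of length $\ell$ is both a right half and a left half, so $D(\ell)\leq D(2\ell)+\beta(\ell)$.
After at most $C\log(2+t)$ doublings we reach the first case, and summation gives~\eqref{dq}.
\end{proof}

\subsection{A Liouville argument}
We conclude by rescaling at a large amplitude, as Michelson~\cite{Mi} did for steady states.

\begin{proof}[Proof of Theorem~\ref{T2}]
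It suffices to prove~\eqref{sup} on the interval of existence.
If no constant works, there are solutions $u_n$ and times $T_n$ such that
\[
 M_n=\sup_{[0,T_n]\times\RR}|u_n|\geq n\bigl(\|u_n(0)\|_{L^\infty}+\log(2+T_n)\bigr).
\]
Rescale by~\eqref{scal} with $r^3=1/M_n$, keeping the notation $u_n$.
Then $|u_n|\leq1$ up to the time $M_n^{4/3}T_n$, and $\delta_n=M_n^{-2/3}\to0$.
The first and the last terms on the right side of~\eqref{dq} tend to zero, uniformly on this time interval.

Choose points $(t_n,x_n)$ in this interval with $|u_n(t_n,x_n)|\geq1/2$.
The Duhamel formula and $|u_n|\leq1$ give $\|u_n(t)\|_{L^\infty}\leq C\ee^{Ct}\|u_n(0)\|_{L^\infty}$, so that $t_n\to\infty$.
They also bound every derivative of $u_n$ uniformly for $t\geq1$.
We translate $(t_n,x_n)$ to the origin and pass to a subsequence.
The limit is a solution of~\eqref{H} with $\delta=0$ on $(-\infty,0]\times\RR$, for which $u$ is regular, $|u|\leq1$, $|u(0,0)|\geq1/2$, and $h(0,0)=0$.

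Let $\alpha=10/21$.
In the limit, \eqref{dq} gives $|h(0,x)|\leq C(1+|x|^\alpha)$, and~\eqref{HL} gives $h(0,x)\leq h(t,x)+C(1+|t|^{5/16})$.
Hence
\[
 h(t,x)\geq-C_0\bigl(1+|x|^\alpha+|t|^{5/16}\bigr),\qquad t\leq0.
\]
For large $R$, let $T=R^{2-\alpha}$, so that $T^{5/16}=R^\alpha$.
We use Proposition~\ref{P1} on $[-T,0]$ with $\bar h=0$, $\omega=1$, $A=\lambda=0$, and
\[
 \Theta=(3C_0+1)\bigl(R^\alpha+R^{\alpha-1}\jb x\bigr),\qquad a=(3C_0+1)R^{\alpha-1}.
\]
Since $|x|^\alpha\leq R^\alpha+R^{\alpha-1}|x|$, we have $z\geq R^\alpha+R^{\alpha-1}|x|$.
Therefore
\[
 \int z^{-7/3}u^2\leq CR^{-1/9}\leq1,\qquad\int z^{-4/3}\leq CR^{1-4\alpha/3},\qquad\Gamma\leq\frac CT.
\]
The second bound in~\eqref{ode2} yields $J(0)\leq CR^{-1-\alpha/3}$.
Since $z(0,x)\leq CR^\alpha$ for $|x|\leq1$, we obtain
\[
 \int_{-1}^1u(0,x)^2\,dx\leq CR^{2\alpha-1}=CR^{-1/21}.
\]
Letting $R\to\infty$ contradicts $|u(0,0)|\geq1/2$.
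\end{proof}

\section{Proof of Theorem~\ref{T3}}\label{sec5}
In this section $\delta=1$, the potential $h$ is $L$-periodic, and $\|\cdot\|$ is the norm of $L^2(0,L)$.

An admissible parabola $P$ at time $t$ extends backward in time to the function $q$ in~\eqref{par} with $T=t+1/\kappa$ and $q(t)=P$.
Given $t'=t-\tau<t$ and $y\in\RR$, let $\tilde y=y+\tau q_x(t',y)$.
A direct computation gives
\[
 q(t',y)+\frac{(x-y)^2}{2\tau}-P(x)=\frac12\Bigl(\kappa+\frac1\tau\Bigr)(x-\tilde y)^2.
\]
For $r\leq1$, we have $|\eta_r*q-q|\leq1$, and so~\eqref{sub} implies
\begin{equation}
 \eta_r*(h-q)(t,x)\leq\eta_r*(h-q)(t',y)+\frac12\Bigl(1+\frac1\tau\Bigr)(x-\tilde y)^2+Cr^{-6}(1+\tau).
 \label{sub2}
\end{equation}
We write $m(t')=\min_x(h-q)(t',x)$.

\subsection{A bound independent of the amplitude}
We first show that the dependence on $M$ in~\eqref{crude} disappears after some time.

\begin{Lemma}\label{L4}
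There are universal constants $C_1\geq1$, $H_1\geq H_*$, and $r\in(0,1]$, and a time $t_*$ depending on the solution, with the following properties.
If $t\geq t_*$ and $P\leq h(t)$ is an admissible parabola, then
\begin{equation}
 \int\bigl(h-P+Z+\jb{x-x_0}\bigr)^{-7/3}(u-P')^2\leq C_1Z^{-1/3}\leq1,\qquad Z\geq H_1,\quad x_0\in\RR.
 \label{bern}
\end{equation}
If moreover $P(y)=h(t,y)$, then $h-P\leq H_1$ on $[y-r,y+r]$.
\end{Lemma}

\begin{proof}
Let $F(t,Z)$ be the supremum of the integral in~\eqref{bern} over $P$ and $x_0$.
We choose $C_1$, then $r$, and then $H_1$.
We claim that, for $Z\geq H_1$,
\begin{equation}
 F(\cdot,Z)\leq4C_1Z^{-1/3}\ \text{on }[t-1,t]\qquad\Longrightarrow\qquad F(t,Z)\leq C_1Z^{-1/3}.
 \label{claim}
\end{equation}

Fix $P\leq h(t)$ and $t'\in[t-1,t)$, and let the minimum $m(t')$ be attained at $y$.
At time $t'$, set $\zeta=h-q-m(t')+Z+\jb{x-y}$.
We apply the assumption in~\eqref{claim} to the parabola $q(t')+m(t')$ and integrate $(\zeta^{-1/6})_x$ from $y$.
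This gives
\[
 \bigl|\zeta(x)^{-1/6}-(Z+1)^{-1/6}\bigr|\leq(C_1r)^{1/2}Z^{-1/6}+Z^{-7/6},\qquad|x-y|\leq r.
\]
If $r$ is small and $H_1$ is large, it follows that
\begin{equation}
 h-q-m(t')\leq Z/4\quad\text{on }[y-r,y+r].
 \label{near}
\end{equation}
Now~\eqref{sub2} with $x=\tilde y$ gives $0\leq m(t')+Z/4+Cr^{-6}$.
Thus $m\geq-Z/3$ on $[t-1,t]$, provided $H_1$ is large.

Take $\bar h(t')=q(t')+\log\frac{T-t}{T-t'}\leq q(t')$, and let $X$ be the trajectory of $\bar u$ with $X(t)=x_0$.
We use Proposition~\ref{P1} with $\Theta=Z+\jb{x-X}$, $\omega=1$, $A=0$, and $a=\lambda=1$.
Since $g\geq-Z/3$, we have $z\geq\frac23Z+|x-X|$.
The parabola $\bar h-Z/3$ lies below $h$, and $z+Z/3\leq\frac32z$.
Hence
\[
 J(t')\leq(3/2)^{7/3}F(t',Z)\leq1,
\]
and~\eqref{hyp} holds on $[t-1,t]$.
As in the proof of Proposition~\ref{P2}, $\Gamma\leq C$ and $\int z^{-4/3}\leq CZ^{-1/3}$.
By~\eqref{ode2}, $J(t)\leq CZ^{-1/3}$, where $C$ does not depend on $C_1$.
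This proves~\eqref{claim} if $C_1$ is large.

Let $U\geq1$ bound $|u|$ on $[0,t]\times\RR$.
By~\eqref{crude}, $F(\cdot,Z)\leq C_1Z^{-1/3}$ on $[0,t]$ for $Z\geq U^2$, again if $C_1$ is large.
Since $F(\cdot,Z)\leq2^{7/3}F(\cdot,2Z)$, the implication~\eqref{claim} allows us to halve $Z$ at the cost of one unit of time.
Thus~\eqref{bern} holds if $t\geq1+2\log_2U$.
By Theorem~\ref{T2}, this is the case for all large $t$.
The last assertion follows from~\eqref{bern} with $Z=H_1$, by the argument for~\eqref{near}.
\end{proof}

\begin{Lemma}\label{L5}
If $t_*\leq t'<t$, then $|m(t)-m(t')|\leq C(1+t-t')$ for every admissible parabola at time $t$.
\end{Lemma}

\begin{proof}
For the upper bound on $m(t)$, use~\eqref{sub2} with $y$ a minimum point at time $t'$ and $x=\tilde y$, together with the last assertion of Lemma~\ref{L4}.
For the lower bound, repeat the proof of Lemma~\ref{L1} for $q+m(t')$, using~\eqref{bern} in place of~\eqref{crude}.
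The condition~\eqref{init} then holds with a universal $Z$.
\end{proof}

\subsection{The contact set}
Fix $t\geq t_*+L$ and omit it from the notation.
Let $\Sigma$ be the set of points $y$ such that
\[
 h(x)\geq h(y)+u(y)(x-y)-\tfrac14(x-y)^2,\qquad x\in\RR.
\]
This set is closed and periodic, and it contains the minimum points of $h$.
Let $d(x)$ be the distance from $x$ to $\Sigma$.
Let $v$ be the continuous function which equals $u$ on $\Sigma$ and is affine on each component of the complement.

\begin{Lemma}\label{L6}
We have
\begin{equation}
 -\tfrac12\ell\leq v(x+\ell)-v(x)\leq C\log(2+\ell),\qquad x\in\RR,\quad\ell>0.
 \label{one}
\end{equation}
Moreover, for all $n\geq1$ and $\ell>0$,
\begin{equation}
 \int_0^L(1+d)^n\,dx\leq C_nL,\qquad\|v(\cdot+\ell)-v\|^2\leq CL\log^2(2+\ell).
 \label{mom}
\end{equation}
\end{Lemma}

\begin{proof}
\textit{Step~1. The gaps.}
For $y\in\Sigma$, set $\xi(y)=y+2u(y)$.
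A point $y$ minimizes $h(x)+(x-\xi)^2/4$ exactly when $y\in\Sigma$ and $\xi(y)=\xi$.
Hence $\xi$ maps $\Sigma$ onto $\RR$.
Adding the defining inequalities at two points of $\Sigma$ shows that $\xi$ is nondecreasing.
It therefore takes equal values at the two ends of each gap, which means that $v'=-1/2$ in the gaps.
This also proves the lower bound in~\eqref{one}.

\textit{Step~2. The upper bound in~\eqref{one}.}
Let $f=S_2h(t)$.
By Lemma~\ref{L5}, $|f-S_{2+\ell}h(t-\ell)|\leq C\ell$ for $1\leq\ell\leq L$.
Consequently,
\begin{equation}
 f(\xi+\ell)+f(\xi-\ell)-2f(\xi)\leq C\min\{\ell,\ell^2\}
 \label{zyg}
\end{equation}
for such $\ell$.
The same bound holds for $\ell<1$ because $f-\xi^2/4$ is concave, and for $\ell>L$ by periodicity.

Let $y<y'$ be points of $\Sigma$ with $u(y')>u(y)$, and put $\xi=\xi(y)$ and $\xi'=\xi(y')>\xi$.
Denote by $\sigma$ the mean slope of $f$ on $[\xi,\xi']$.
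We halve this interval repeatedly, always keeping the left half.
By~\eqref{zyg}, the mean slope decreases in total by at most $C\log(2+\xi'-\xi)$.
Since $h(y)+(\cdot-y)^2/4$ touches $f$ from above at $\xi$ with slope $u(y)$, we get
\[
 \sigma\leq u(y)+C\log(2+\xi'-\xi).
\]
Keeping the right halves instead gives $u(y')\leq\sigma+C\log(2+\xi'-\xi)$.
Since $\xi'-\xi=y'-y+2(u(y')-u(y))$, we conclude that $u(y')-u(y)\leq C\log(2+y'-y)$.
As $v$ decreases in the gaps, \eqref{one} follows.

\textit{Step~3. Counting large drops.}
Suppose that $\RR/L\ZZ$ contains $k\geq1$ nonoverlapping intervals, across each of which $v$ decreases by at least $\mu$.
Let $\ell_1,\ldots,\ell_k$ be the lengths of the complementary intervals.
The total change of $v$ is zero, so~\eqref{one} and the concavity of the logarithm give
\[
 k\mu\leq C\sum_{i=1}^k\log(2+\ell_i)\leq Ck\log(2+L/k).
\]
Thus $k\leq CL\ee^{-c\mu}$ for $\mu\geq C$.
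By Step~1, this bounds the number of gaps of length at least $2\mu$, which proves the first estimate in~\eqref{mom}.
For $\ell\leq L$, choose a maximal nonoverlapping family of intervals $[x,x+\ell]$ with $v(x)-v(x+\ell)\geq\mu$.
We see that the set of all such $x\in[0,L]$ has measure at most $C\ell L\ee^{-c\mu}$.
Together with~\eqref{one}, this proves the second estimate.
The case $\ell>L$ follows by periodicity.
\end{proof}

\begin{Lemma}\label{L7}
For every $x_0\in\RR$,
\begin{equation}
 \int_{x_0-1}^{x_0+1}|u-v(x_0)|^2\,dx\leq C\bigl(1+d(x_0)\bigr)^{10}.
 \label{loc}
\end{equation}
\end{Lemma}

\begin{proof}
Write $d=d(x_0)$, let $y_0\in\Sigma$ be a point nearest to $x_0$, and set
\[
 P(x)=h(y_0)+u(y_0)(x-y_0)-\tfrac12(x-y_0)^2.
\]
Then $h-P\geq(x-y_0)^2/4$ and $m(t)=0$.
By Lemma~\ref{L5}, $m(t-1)\leq C$.
We apply~\eqref{sub2} with $\tau=1$ and with $y$ a minimum point at time $t-1$.
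By Lemma~\ref{L4}, we get
\[
 \eta_r*(h-P)(x)\leq C+(x-\tilde y)^2,\qquad x\in\RR.
\]
Taking $x=\tilde y$ shows that $|\tilde y-y_0|\leq C$.
Hence $z=h-P+H_1+\jb{x-x_0}$ satisfies
\[
 \int_{x_0-2}^{x_0+2}z\,dx\leq C(1+d)^2.
\]
Let $Z$ be the maximum of $z$ on $[x_0-1,x_0+1]$.
By~\eqref{bern} and Lemma~\ref{L8} below, $z\geq Z/2$ on a subinterval of $[x_0-2,x_0+2]$ of length $Z^{-1/2}$.
Therefore $Z\leq C(1+d)^4$, and~\eqref{bern} gives
\[
 \int_{x_0-1}^{x_0+1}(u-P')^2\,dx\leq Z^{7/3}\leq C(1+d)^{10}.
\]
Finally, $|P'-v(x_0)|\leq C(1+d)$ on this interval, by~\eqref{one}.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $t\geq t_*+L$, and set $o(x)=\|u-v(x)\|_{L^2(x-1,x+1)}$.
By~\eqref{mom} and~\eqref{loc},
\begin{equation}
 \int_0^L(1+o)^n\,dx\leq C_nL,\qquad n\geq1.
 \label{osc}
\end{equation}
Together with~\eqref{one}, this gives $\|u-v\|^2\leq CL$.
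Using~\eqref{mom} again, we obtain
\begin{equation}
 \|u(\cdot+\ell)-u\|^2\leq CL\log^2(2+\ell),\qquad\ell>0.
 \label{inc}
\end{equation}

Next, let $k\geq1$ be an integer.
In the $H^k$ energy estimate, the term containing undifferentiated $u$ is removed by an integration by parts, so that
\[
 \frac12\frac{d}{dt}\|\partial_x^ku\|^2+\|\partial_x^{k+2}u\|^2
 \leq\|\partial_x^{k+1}u\|^2+C_k\sum_{j=1}^k\int_0^L|\partial_x^ju|\,|\partial_x^{k+1-j}u|\,|\partial_x^ku|\,dx.
\]
On $I=(x-1,x+1)$, the Gagliardo-Nirenberg inequality for $u-v(x)$ gives
\[
 \|\partial_x^ju\|_{L^3(I)}\leq C_k\,o(x)^{1-\theta_j}\bigl(o(x)+\|\partial_x^{k+2}u\|_{L^2(I)}\bigr)^{\theta_j},\qquad
 \theta_j=\frac{j+1/6}{k+2},\quad1\leq j\leq k+1.
\]
In each cubic term, the exponents add up to $(2k+3/2)/(k+2)<2$.
The corresponding sums for $|\partial_x^{k+1}u|^2$ and $|\partial_x^ku|^2$ are also less than $2$.
We apply Young's inequality on $I$, integrate over $x\in[0,L]$, and use~\eqref{osc}.
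The result is
\[
 \frac{d}{dt}\|\partial_x^ku\|^2+\|\partial_x^ku\|^2\leq C_kL,\qquad t\geq t_*+L,
\]
which proves~\eqref{sob} for integer $s$.

For $0<s<1$, Parseval's identity gives
\[
 \bigl\||\partial_x|^su\bigr\|^2=c_s\int_0^\infty\|u(\cdot+\ell)-u\|^2\,\frac{d\ell}{\ell^{1+2s}},
\]
with $c_s$ independent of $L$.
We bound the squared increment by $\ell^2\|u_x\|^2$ for $\ell\leq1$, and by~\eqref{inc} for $\ell\geq1$.
The remaining values of $s$ follow by interpolation.
\end{proof}

\begin{Remark}
The power $1/2$ in~\eqref{sob} cannot be lowered.
Nonzero steady states bifurcate from zero at the period $2\pi$, and they exist for an interval of periods; see~\cite{Mi}.
Every large $L$ is a multiple of a period in a fixed compact subinterval, and the corresponding steady state satisfies $\||\partial_x|^su\|\geq c_sL^{1/2}$.
\end{Remark}

\section{Proof of Proposition~\ref{P1}}\label{sec6}
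We fix a time at which~\eqref{hyp} holds, and we write $p=7/3$ and $\mathcal D=\int\rho w_{xx}^2$.
The constants $C$ do not depend on $H_*$, which is chosen at the end.

\subsection{The sixth power}
The next lemma is where we use $p<5/2$.

\begin{Lemma}\label{L8}
Assume that $z\geq H_*$, $|z_x-w|\leq2$, and $\int z^{-7/3}w^2\leq1$, where $H_*$ is large.
Let $Z=z(x_1)$ and $I=[x_1,x_1+Z^{-1/2}]$.
Then $Z/2\leq z\leq2Z$ on $I$, and
\begin{equation}
 \int_I\frac{w^6}{z^4}\leq CZ^{-1/6}\int_I\Bigl(w_{xx}^2+\frac{w^4}{z}\Bigr).
 \label{six}
\end{equation}
\end{Lemma}

\begin{proof}
Since $|(z^{-1/6})_x|\leq z^{-7/6}(|w|+2)$, the Cauchy-Schwarz inequality gives $|z^{-1/6}-Z^{-1/6}|\leq3Z^{-1/4}$ on $I$.
This proves the first assertion.
With all norms taken on $I$, it follows that $\|w\|_{L^2}^2\leq CZ^{7/3}$.
We use the interpolation inequality
\[
 \|w\|_{L^\infty}\leq C\|w\|_{L^2}^{3/4}\|w_{xx}\|_{L^2}^{1/4}+CZ^{1/4}\|w\|_{L^2}.
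\]
If $\|w_{xx}\|_{L^2}\leq Z\|w\|_{L^2}$, then $\|w\|_{L^\infty}^2\leq CZ^{17/6}$, and so $w^6/z^4\leq CZ^{-1/6}w^4/z$.
Otherwise,
\[
 \int_Iw^6\leq C\|w\|_{L^2}^5\|w_{xx}\|_{L^2}\leq CZ^{-1}\|w\|_{L^2}^4\|w_{xx}\|_{L^2}^2\leq CZ^{11/3}\|w_{xx}\|_{L^2}^2.
\]
In both cases, \eqref{six} follows.
\end{proof}

Every half-line $[x_1,\infty)$ is a union of consecutive intervals of this kind, and $\rho$ varies by a bounded factor on each of them.
Summing~\eqref{six} and letting $x_1\to-\infty$, we obtain
\begin{equation}
 \int\frac{\rho w^6}{z^4}\leq CH_*^{-1/6}\Bigl(\mathcal D+\int\frac{\rho E^2}{z}\Bigr).
 \label{six2}
\end{equation}

\subsection{The derivative of the weighted energy}

\begin{proof}[Proof of Proposition~\ref{P1}]
We have $dJ/dt=\int(D_t(\rho E)+\bar u_x\rho E)$.
Inserting~\eqref{gw} and integrating by parts, we find that $dJ/dt=I_1+I_2$, where
\begin{align*}
 I_1&=\int\rho\Bigl(E\frac{D_t\omega}{\omega}+\frac{pE}{z}\Bigl(\frac{w^2}2-D_t\Theta\Bigr)+\bar u_x(A-w^2)\Bigr)+\frac23\int\rho_xw^3,\\
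 I_2&=-2\int(\rho w)_{xx}w_{xx}-2\delta\int\rho ww_{xx}-p\int\Bigl(\frac{\rho E}{z}\Bigr)_xw_{xx}+p\delta\int\frac{\rho E}{z}w_x.
\end{align*}

\textit{Step~1. The first-order terms.}
Note that $\rho_x/\rho=\omega_x/\omega-p(w+\Theta_x)/z$ and
\[
 \tfrac12Ew^2-\tfrac23w^4\leq-\tfrac16E^2+AE.
\]
The remaining cubic terms satisfy
\[
 \Bigl(\frac{pa}{z}+\frac{|\omega_x|}{\omega}\Bigr)|w|^3\leq\frac{w^4}{18z}+Cw^2\Bigl(\frac{a^2}{z}+z\frac{\omega_x^2}{\omega^2}\Bigr).
\]
Since $p/6-1/18=1/3$, we get
\begin{equation}
 I_1\leq-\frac13\int\frac{\rho E^2}{z}+\int\rho E\Bigl(|\bar u_x|+\frac{Ca^2}{z}+p\frac{A-D_t\Theta}{z}+\frac{D_t\omega}{\omega}+Cz\frac{\omega_x^2}{\omega^2}\Bigr).
 \label{I1}
\end{equation}

\textit{Step~2. The higher-order terms.}
Set $Q_0=\lambda+a/z$ and $Q=Q_0+w^2/z^2$.
Then
\[
 \delta\leq Q,\qquad\frac{|z_x|}{z}+\frac{|\rho_x|}{\rho}\leq CQ^{1/2},\qquad\frac{|\rho_{xx}|}{\rho}\leq C\Bigl(Q+\frac{|w_x|}{z}\Bigr),\qquad\frac Ez\leq Q^{1/2}|w|+\frac Az.
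\]
Define
\[
 \mathcal X=\int\rho Qw_x^2,\qquad\mathcal Y=\int\rho\Bigl(Q^2w^2+\frac{QA^2}{z^2}\Bigr).
\]
Expanding the derivatives in $I_2$ and using the Cauchy-Schwarz inequality, we obtain
\[
 I_2\leq-2\mathcal D+C\bigl(\mathcal X^{1/2}+\mathcal Y^{1/2}\bigr)\mathcal D^{1/2}+C\mathcal X^{1/2}\mathcal Y^{1/2}.
\]
One more integration by parts gives
\begin{align*}
 \mathcal X&=-\frac13\int w^3\bigl(\rho z^{-2}w_x\bigr)_x-\int w\,(\rho Q_0w_x)_x\\
 &\leq C\int\rho Q|w|\bigl(|w_{xx}|+Q^{1/2}|w_x|\bigr)
 \leq C\mathcal Y^{1/2}\bigl(\mathcal D^{1/2}+\mathcal X^{1/2}\bigr).
\end{align*}
Hence $\mathcal X\leq C(\mathcal Y\mathcal D)^{1/2}+C\mathcal Y$, and Young's inequality yields
\begin{equation}
 I_2\leq-\mathcal D+C\mathcal Y.
 \label{I2}
\end{equation}

\textit{Step~3. Absorbing the errors.}
We have $Q^2w^2\leq3w^6/z^4+3E(\lambda^2+a^2/z)$.
Since $A\leq z^{5/2}$ and $Q_0\leq4$, we also have
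\[
 \frac{QA^2}{z^2}\leq\frac{Aw^2}{z^{3/2}}+\frac{4A^2}{z^2}\leq CH_*^{-1/2}\frac{E^2}{z}.
\]
By~\eqref{six2},
\[
 \mathcal Y\leq CH_*^{-1/6}\Bigl(\mathcal D+\int\frac{\rho E^2}{z}\Bigr)+3\int\rho E\Bigl(\lambda^2+\frac{a^2}{z}\Bigr).
\]
If $H_*$ is large, \eqref{I2} therefore implies
\[
 I_2\leq\frac1{12}\int\frac{\rho E^2}{z}+C\int\rho E\Bigl(\lambda^2+\frac{a^2}{z}\Bigr).
\]
Adding~\eqref{I1} gives~\eqref{main}.
\end{proof}

\end{document}
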